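\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,enumerate,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\del}{\partial}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\CP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Frac}{\operatorname{Frac}}
\newcommand{\divi}{\operatorname{div}}

\begin{document}
\title[Quadric surface bundles with very general discriminant]{Stable rationality of quadric surface bundles with very general discriminant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $S$ be a very general rational surface and let $\Delta\subset S$ be a very general smooth connected curve with $K_S\cdot\Delta<0$.
We determine which quadric surface bundles with discriminant $\Delta$ are stably rational, unless the associated double cover is birational to a K3 surface.
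They are the bundles which have a rational section or which restrict to a pencil of quadrics on the fibres of a ruling of $S$, and all of these are rational.
The underlying vector bundle and the Clifford class are arbitrary.
\end{abstract}

\maketitle

\section{Introduction}

Hassett, Pirutka and Tschinkel \cite{HPT} used the degeneration method of Voisin \cite{voisin} and Colliot-Th\'el\`ene--Pirutka \cite{CTP} to find stably irrational quadric surface bundles over $\CP^2$ that deform to rational ones.
Schreieder \cite{Sch} then decided stable rationality for the very general bundle over $\CP^2$ defined by a quadratic form on a sum of line bundles, leaving two types with sextic discriminant, and he obtained partial results over $\CP^1\times\CP^1$.
Bini, Kapustka and Kapustka \cite{BKK} treated certain further families over $\CP^2$.
These arguments start from a presentation of the bundle by a matrix and degenerate its entries.

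In this paper we work with the discriminant curve alone.
This allows us to treat all bundles with a given discriminant at once, over rational surfaces of any Picard number.

Let $S$ be a smooth complex projective rational surface.
Let $q:\mathcal E\to M$ be a quadratic form on a vector bundle of rank four, with values in a line bundle, such that the divisor $\Delta$ of $\det q$ is smooth.
We call the smooth fourfold $X=\{q=0\}\subset\CP(\mathcal E)$ a \emph{quadric surface bundle with discriminant $\Delta$}.
We have $\Delta\in|2L|$ with $L=2M-\det\mathcal E$, and we denote by $\pi:T\to S$ the double cover branched along $\Delta$.

\begin{theorem}\label{thm:main}
Let $S$ be $\CP^1\times\CP^1$ or the blow-up of $\CP^2$ in $n\geq0$ very general points.
Let $L$ be a line bundle with $K_S\cdot L<0$, such that a general member of $|2L|$ is smooth and connected, and let $\Delta\in|2L|$ be very general.
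Assume that $T$ is not birational to a K3 surface.
Then the following are equivalent for every quadric surface bundle $X\to S$ with discriminant $\Delta$:
\begin{enumerate}
\item $X$ is rational;\label{it:rat}
\item $X$ is stably rational;\label{it:stab}
\item $X$ admits an integral decomposition of the diagonal;\label{it:dec}
\item $X\to S$ has a rational section, or $S$ has a ruling with fibre $F$ such that $\Delta\cdot F=4$ and $M\cdot F$ is odd.\label{it:geom}
\end{enumerate}
\end{theorem}

The inequality $K_S\cdot\Delta<0$ implies $H^1(\Delta,\OO_\Delta(\Delta))=0$, so that $\Delta$ follows every small deformation of $S$.
Hence any pair $(S,\Delta)$ as above, with $\Delta$ connected and $K_S\cdot\Delta<0$, deforms to a very general pair as in the theorem.
No ampleness is required of $\Delta$.
The proof also shows that the excluded pairs are exactly those with $p_g(T)=1$.

For del Pezzo surfaces the inequality is automatic, and the base can be kept fixed.

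\begin{corollary}\label{cor:dP}
Let $S$ be a del Pezzo surface of degree at least two, or a general one of degree one.
Then the conclusion of Theorem \ref{thm:main} holds for $S$.
In particular, let $\Delta\in|2L|$ be very general, where $L$ is ample and $K_S+L$ is big.
Then a quadric surface bundle with discriminant $\Delta$ is stably rational if and only if it has a rational section.
\end{corollary}

We do not settle the K3 case, which contains the two types left open in \cite{Sch}: cubic fourfolds containing a plane and Verra fourfolds.
Their very general members have recently been shown to be irrational by means of quantum cohomology, see \cite{singh}, \cite[Section 7]{fay} and the work of Gu\'er\'e cited there.
Their stable rationality remains open.
Theorem \ref{thm:main} shows that, in the range $K_S\cdot\Delta<0$, no difficulty of another kind occurs over any rational surface; see also Section \ref{subsec:K3}.

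For the proof, we specialize $S$ until it contains a nodal anticanonical curve $B$, and we specialize $\Delta$ to a divisor that contains $2B$.
The limit of $X$ is not known explicitly.
We show that it has a nonzero unramified Brauer class as soon as the Clifford class of $X$ is nonzero on one small torus around the node of $B$.
A Picard--Lefschetz argument shows that every nonzero Clifford class can be brought into this position, without any classification of monodromy orbits.
Schreieder's specialization theorem then applies.

The shape of the limiting discriminant is modelled on the examples of \cite{HPT} and \cite{ABP}, and the local computation of its Brauer class follows Pirutka \cite{pirutka}; see also \cite{KT}.
Monodromy of discriminant covers was used for conic bundles by Hassett, Kresch and Tschinkel \cite{HKT}.

\subsection{Conventions and notations}
We work over $\C$, and the cohomology of a topological space has coefficients in $\Z/2$ unless we say otherwise.
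On a compact surface we identify $H_2$ with $H^2$.
Line bundles are written additively, and $\CP(\mathcal E)$ is the space of lines in $\mathcal E$.
A ruling is a morphism to $\CP^1$ whose general fibre is $\CP^1$.
Very general means outside a countable union of proper closed subsets.

\section{Clifford classes and unramified cohomology}

Let $K\supset\C$ be a field and let $q=\langle c_1,\dots,c_4\rangle$ be a non-degenerate form over $K$, with quadric $Q$.
Its discriminant and its Clifford invariant are
$$
d=c_1c_2c_3c_4\in K^\ast/(K^\ast)^2\quad\text{and}\quad\beta=\sum_{i<j}(c_i,c_j)\in\Br(K)[2].
$$
The quadric $Q$ has a $K$-point if and only if $\beta$ vanishes over $K(\sqrt d)$, see \cite[Chapters V and VII]{lam}.
If $d$ is nontrivial, then $\Br(K)[2]\to\Br(K(Q))$ is injective, see \cite{arason} or \cite[Theorem 3]{Sch}.

We will use the following result, see \cite[Theorems 1 and 9]{Sch}.

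\begin{theorem}[Schreieder]\label{thm:Sch}
Let $\mathcal X$ be flat and projective over the local ring of a point on a smooth complex curve, with integral geometric fibres.
Suppose that the special fibre $Y$ has a morphism to a rational surface whose generic fibre is a smooth quadric surface of nontrivial discriminant, and that $H^2_{nr}(\C(Y)/\C,\Z/2)\neq0$.
Then no smooth projective model of the geometric generic fibre admits an integral decomposition of the diagonal.
\end{theorem}

Let now $K=\C(S)$ for a smooth projective rational surface $S$.
A class $\beta\in\Br(K)[2]$ has a residue $\del_\Gamma\beta\in\C(\Gamma)^\ast/(\C(\Gamma)^\ast)^2$ along each integral curve $\Gamma\subset S$.
The residues satisfy \emph{reciprocity}: for each closed point of $S$, the sum of their orders on all branches of all curves through that point is even.
Conversely, every finite collection of residues that satisfies reciprocity comes from a unique class in $\Br(K)[2]$, see \cite[\S3, Theorem 1]{AM}.

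Let $X\to S$ be a quadric surface bundle with discriminant $\Delta\neq\emptyset$.
A rational section of $M$ turns $q$ into a form over $K$, and $\C(T)=K(\sqrt d)$.
Changing the section changes $\beta$ by a symbol $(c,d)$.
The \emph{Clifford class} $\alpha=\pi^\ast\beta$ is therefore independent of this choice.
At the generic point of any curve in $S$, the form $q$ is similar to $\langle u_1,u_2,u_3,u_4d\rangle$ with units $u_i$.
Hence $\alpha$ lies in $\Br(T)[2]$, which is the quotient of $H^2(T)$ by the classes of line bundles.
It vanishes if and only if $X\to S$ has a rational section.
By \cite{APS} and \cite{deJong}, every element of $\Br(T)[2]$ is a Clifford class, so bundles without rational section exist whenever $p_g(T)>0$.

If $j$ denotes the inclusion of the complement of the branch locus, there is an exact sequence
\begin{equation}\label{eq:smith}
0\to\Z/2\to\pi_\ast\Z/2\to j_!\Z/2\to0.
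\end{equation}
If $\Delta$ is connected, then $H^1(S)=H^1(S,\Delta)=0$ and so $H^1(T)=0$.

\begin{lemma}\label{lem:rational}
Condition (\ref{it:geom}) of Theorem \ref{thm:main} implies that $X$ is rational.
If $\Delta$ is connected and $H^0(S,K_S+L)=0$, then $X\to S$ has a rational section.
\end{lemma}

\begin{proof}
A smooth quadric with a rational point is rational.
Suppose next that $\Delta\cdot F=4$ and that $M\cdot F$ is odd.
The generic fibre of the ruling is $\CP^1_k$ with $k=\C(\CP^1)$, and $\mathcal E$ splits on it.
The four diagonal entries of $q$ have odd degrees with sum four.
If one of these degrees is negative, then the entry vanishes and there is a rational section.
Otherwise all of them are one.
The generic fibre of $X\to\CP^1$ is then a hypersurface of bidegree $(1,2)$ in $\CP^1_k\times\CP^3_k$, which projects birationally onto $\CP^3_k$.

Under the assumptions of the second statement, $H^1(T)=0$, so that $H^3(T,\Z)$ has no $2$-torsion.
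Moreover, $p_g(T)=h^0(K_S+L)=0$.
Hence $\Br(T)[2]=0$.
\end{proof}

We say that a triple $(S,B,L)$ is \emph{admissible} if
\begin{itemize}
\item $S$ is a smooth projective rational surface;
\item $B=\{b=0\}\in|-K_S|$ is an integral curve with a node $\mathfrak n$, and $B$ meets every curve in $S$;
\item $L$ is ample, and $N:=K_S+L$ is effective and nonzero.
\end{itemize}
The normalization $B^\nu$ of $B$ is $\CP^1$.
By adjunction, the second condition implies that a curve of negative self-intersection is either $B$ or a $(-1)$-curve.

\begin{lemma}\label{lem:delta}
Let $(S,B,L)$ be admissible.
Then $N$ is nef and $L^2\geq3$.
There is a section $\delta\in H^0(S,2N)$ with $\delta(\mathfrak n)\neq0$ which is not a square, whose restriction to $B^\nu$ is a square, and such that one of the following holds:
\begin{enumerate}[(i)]
\item $N^2>0$, and $\divi\delta$ meets $B$ in a single point $p$;
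\item $N$ is a multiple of the fibre $F$ of a ruling, and $\divi\delta$ is supported on two fibres $F_1,F_2$, where $F_i$ meets $B$ in a single point $p_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $N\cdot B>0$.
Indeed, if $B^2\leq0$, then $N\cdot B=L\cdot B-B^2>0$, and if $B^2>0$, then $B$ is positive on every curve.
For a $(-1)$-curve $E$ we have $N\cdot E=L\cdot E-1\geq0$.
Since $N$ is effective, it is nef.
The number $N\cdot L$ is positive and even.
Hence $L^2=N\cdot L+B\cdot L\geq3$, and Riemann--Roch gives $h^0(N)\geq1+\frac12N\cdot L\geq2$.

Suppose that $N^2>0$ and put $m=N\cdot B$.
Let $\tau\in\Pic^0(B)\simeq\C^\ast$ be the element of order two.
As $\C^\ast$ is divisible, there is a smooth point $p\in B$ with $mp\sim N|_B+\tau$.
By Kawamata--Viehweg vanishing, $H^1(S,2N-B)=0$, and so there is some $\delta$ with $\divi(\delta|_B)=2mp$.
If $\delta$ were a square, we would get $mp\sim N|_B$, which is false.

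Suppose that $N^2=0$.
By the Hodge index theorem, the moving part of $|N|$ is proportional to $N$, so it is composed with a base point free pencil.
This is a ruling because $K_S\cdot N<0$.
Thus $N=kF$ with $k\geq1$.
The double cover $B^\nu\to\CP^1$ ramifies at two points $p_1,p_2$.
They do not lie over $\mathfrak n$, because the two points over $\mathfrak n$ form a fibre.
Let $F_i$ be the fibre through $p_i$ and take $\delta$ with divisor $(2k-1)F_1+F_2$.
It is not a square, since $\C(\CP^1)$ is algebraically closed in $\C(S)$.

In both cases the divisor of $\delta$ on $B^\nu\simeq\CP^1$ is even.
\end{proof}

The section $\delta$ defines a nontrivial class $d\in K^\ast/(K^\ast)^2$, where $K=\C(S)$.

\begin{proposition}\label{prop:unramified}
In the situation of Lemma \ref{lem:delta}, let $q$ be a form of rank four over $K$ with discriminant $d$, Clifford invariant $\beta$ and quadric $Q$.
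Assume that
\begin{enumerate}[(a)]
\item $\del_\Gamma\beta\in\{1,d|_\Gamma\}$ for every curve $\Gamma\not\subset\divi(b\delta)$;
\item in case (ii), $\del_\Gamma\beta=1$ for every curve $\Gamma\neq B$ which dominates $\CP^1$;
\item $r:=\del_B\beta$ has odd order at a point of $B^\nu$ over $\mathfrak n$.
\end{enumerate}
Then $H^2_{nr}(K(Q)/\C,\Z/2)\neq0$.
\end{proposition}

\begin{proof}
We first show that $r$ by itself satisfies reciprocity.
At a point of $B$ where $\delta\neq0$, the other residues of $\beta$ have even order by (a).
So $r$ has even order at each such smooth point, and its two orders over $\mathfrak n$ have even sum.
In case (i), the order at $p$ is then even as well, because a principal divisor has degree zero.

In case (ii), we have $F\cdot B=2$ and every component of $F_i$ meets $B$.
Hence $F_i$ is a smooth rational curve, or a union of two such curves which meet only at $p_i$.
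By (b) and reciprocity, the residue of $\beta$ along a component of $F_i$ has even order away from $p_i$, so it is trivial.
Reciprocity at $p_i$ now shows that $r$ has even order there.

It follows that there is a class $\beta_0\in\Br(K)[2]$ with residue $r$ along $B$ and no other residue.
It is nonzero by (c), and it stays nonzero over $K(Q)$ because $d$ is nontrivial.
We claim that it is unramified over $K(Q)$.

Let $v$ be a discrete valuation of $K(Q)$ over $\C$.
We may assume that $v$ is nontrivial on $K$.
Let $z\in S$ be its centre and let $R$ be the henselization of $\OO_{S,z}$.
Then $\Frac R$ embeds into the completion $K(Q)_v$, and $\Br(R)=\Br(\kappa(z))=0$ by Tsen's theorem.
By purity, a Brauer class of $\Frac R$ vanishes if it has no residue at any prime of height one.

If $z\notin B$, this applies to $\beta_0$.
It also applies to $\beta_0$ if $z$ is a smooth closed point of $B$, since $r$ is a square in the fraction field of the henselization of $\OO_{B,z}$.
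If $z$ is the node or the generic point of $B$, then $d$ is a square in $\Frac R$.
By (a), the class $\beta-\beta_0$ then has no residue on $R$, and so $\beta_0=\beta$ over $K(Q)_v$.
Over this field $d$ is a square and $Q$ has a point, so $\beta$ vanishes.
In all cases $\beta_0$ vanishes over $K(Q)_v$, which proves the claim.
\end{proof}

\section{A monodromy result}\label{sec:monodromy}

We fix an admissible triple $(S,B,L)$ and a section $\delta$ as in Lemma \ref{lem:delta}, and we put
$$
f_0:=b^2\delta\in H^0(S,2L).
$$
For $f\in H^0(S,2L)$, let $\pi:T_f\to S$ be the double cover $w^2=f$.

Choose analytic coordinates $x,y$ at $\mathfrak n$ and a local trivialization of $L$, such that $f_0=x^2y^2$.
For small $\epsilon_1,\epsilon_2>0$, consider the torus
$$
\gamma=\{|x|=\epsilon_1,\ |y|=\epsilon_2\}\subset S.
$$
If $f$ is close to $f_0$, then $f/f_0$ is close to $1$ on $\gamma$, and $w=xy\sqrt{f/f_0}$ lifts $\gamma$ to $T_f$.
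We denote the class of the lift by $e\in H_2(T_f)$.
Two choices of $(\epsilon_1,\epsilon_2)$ give the same class once $f$ is close enough to $f_0$.

\begin{proposition}\label{prop:monodromy}
There are sections $f$ arbitrarily close to $f_0$, with $T_f$ smooth, which have the following property.
Every $a\in H^2(T_f)\setminus\pi^\ast H^2(S)$ is conjugate, under the monodromy of the family of smooth surfaces $T_{f'}$ with $f'\in H^0(S,2L)$, to a class $a'$ with $a'\cdot e=1$.
\end{proposition}

The proof rests on three lemmas.

\begin{lemma}\label{lem:system}
We have $H^1(S,2L)=0$.
The system $|2L|$ has no base points, restricts onto $|2L|_B|$, embeds $S\setminus B$, and separates each point of $S\setminus B$ from every other point of $S$.
Its locus of singular members has at most one component of codimension one.
A general member of such a component is irreducible and has a single node.
\end{lemma}

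\begin{proof}
By Kodaira vanishing, $H^1(S,2L-B)=0$.
The line bundle $2L|_B$ has degree at least two on an integral curve of arithmetic genus one, so it is globally generated and has no $H^1$.
Hence $H^1(S,2L)=0$, restriction to $B$ is surjective, and there are no base points on $B$.

We apply Reider's theorem \cite[Theorem 1]{reider} to $2L-B=K_S+2L$.
Here $(2L)^2\geq12$, and $2L$ has degree at least two on every curve.
The theorem says that $K_S+2L$ has no base points, and that two points, possibly infinitely near, which it does not separate lie on a curve $E$ with $L\cdot E=1$ and $E^2=0$.
If $E\neq B$, then $K_S\cdot E<0$, so $K_S\cdot E=-2$ and $N\cdot E=-1$.
This is impossible because $N$ is nef.
The sections $bs$ with $s\in H^0(K_S+2L)$ thus give the remaining assertions of the second sentence.

At a smooth point of $B$, being singular imposes at least two conditions on $|2L|$, as one sees from the sections $bs$, and at all but finitely many such points it imposes three.
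At $\mathfrak n$ it imposes at least two conditions, because some section of $2L|_B$ vanishes to order exactly one on a branch.
So the members that are singular somewhere on $B$ have codimension at least two.
The members that are singular on $S\setminus B$ form a dense subset of the dual variety of the image of $S$, which is irreducible.
If this is a hypersurface, then by biduality its general member has exactly one singular point, and that point is a node.

If such a member were reducible, it would be $C_1+C_2$ with $C_1\cdot C_2=1$ and $C_i^2=2L\cdot C_i-1\geq1$.
The Hodge index theorem would give $C_1^2=C_2^2=1$, contradicting $(2L)^2\geq12$.
\end{proof}

Fix $x_0\in S$ with $f_0(x_0)\neq0$ and consider the affine space
$$
A=\{f\in H^0(S,2L)\mid f(x_0)=f_0(x_0)\},
$$
which is a chart of $|2L|$.
Let $A^\circ\subset A$ be the open set where $T_f$ is smooth.
For $f\in A^\circ$, the branch curve is ample, hence connected, and so $H^1(T_f)=0$.

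\begin{lemma}\label{lem:invariant}
For $f\in A^\circ$, every $\pi_1(A^\circ)$-invariant class $a\in H^2(T_f)$ lies in $\pi^\ast H^2(S)$.
\end{lemma}

\begin{proof}
Let $\mathcal T\to A$ be the family of all $T_f$.
A square root of $f_0(x_0)$ gives a section of it.
By Lemma \ref{lem:system}, the part of $\mathcal T$ over $S\setminus\{x_0\}$ is a bundle of affine spaces over the total space of $L|_{S\setminus\{x_0\}}$.
The rest has codimension two, and $\mathcal T$ is smooth along it because $w\neq0$ there.
Hence $\mathcal T$ is smooth and $H^2(\mathcal T)=H^2(S)$.
It suffices to extend $a$ to the complement of a subset of codimension two in $\mathcal T$.

Since $H^1(T_f)=0$ and there is a section, the Leray spectral sequence gives a class $\tilde a\in H^2(\mathcal T|_{A^\circ})$ which extends $a$ and vanishes on the section.
Let $D$ be a sufficiently small dense open subset of the divisorial component of $A\setminus A^\circ$, if there is one.
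Let $\mathcal D$ be the complement of the nodes of the fibres in $\mathcal T|_D$.
The obstruction to extending $\tilde a$ across $\mathcal D$ is its residue in $H^1(\mathcal D)$.

A fibre of $\mathcal D\to D$ is a double cover of $S$ minus a point, and its branch curve is connected by Lemma \ref{lem:system}.
By (\ref{eq:smith}), it has no $H^1$.
So $H^1(\mathcal D)=H^1(D)$, and the residue can be computed on the section, where it is zero.
\end{proof}

\begin{lemma}\label{lem:torus}
There are sections $f\in A^\circ$ arbitrarily close to $f_0$ for which $e\notin\pi^\ast H^2(S)$.
\end{lemma}

\begin{proof}
Let $g\in H^0(S,2L)$ be general with $g(x_0)=0$.
By Lemma \ref{lem:system}, $g(\mathfrak n)\neq0$, and $g|_B$ has a simple zero at a point where $\delta\neq0$.
Take $f=f_0+tg$ with $t\neq0$ small, and let $\Delta=\{f=0\}$.
The torus $\gamma$ bounds the solid torus $\Theta=\{|x|=\epsilon_1,\ |y|\leq\epsilon_2\}$.
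We first construct a loop $\lambda\subset\Delta$ which crosses $\Theta$ once.

Let $\Omega$ be the unramified double cover of $S\setminus\divi(g\delta)$ on which the section $-g/\delta$ of $\OO(2B)$ has a square root $h$.
Choose a loop $\lambda_0$ in $B\setminus\divi(g\delta)$ which passes once through $\mathfrak n$, from one branch to the other, and which crosses the circle $B\cap\Theta$ exactly once.
After adding, if necessary, a circuit around the simple zero of $g$, the loop $\lambda_0$ lifts to a loop in $\Omega$.
The curve $\{b=\sqrt t\,h\}\subset\Omega$ maps into $\Delta$, and it is a smoothing of the nodal curve $\{b=0\}\subset\Omega$.
For small $t$, the lift of $\lambda_0$ deforms to a loop on this smoothing that runs through the neck at the node.
Its image is the desired loop $\lambda$.

Since $H_1(S)=0$, there is a $2$-chain $\sigma$ modulo $2$ with boundary $\lambda$.
The transfer $\pi^!$ is a chain map which, modulo $2$, kills all chains in $\Delta$.
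Thus $\pi^!\sigma$ is a cycle on $T_f$, and $\pi_\ast\pi^!\sigma=2\sigma=0$.
It is therefore orthogonal to $\pi^\ast H^2(S)$.
On the other hand,
$$
e\cdot\pi^!\sigma=\gamma\cdot\sigma=\Theta\cdot\lambda=1.
$$
This proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:monodromy}]
Take $f$ as in Lemma \ref{lem:torus}.
By Lemma \ref{lem:system} and the Picard--Lefschetz formula, the image $G$ of $\pi_1(A^\circ)$ in the automorphism group of $H^2(T_f)$ is generated by the transvections $u\mapsto u+(u\cdot\nu)\nu$, where the vanishing cycles $\nu$ form a single $G$-orbit; see \cite[Chapter 3]{voisin-book}.

By Lemma \ref{lem:invariant}, neither $a$ nor $e$ is fixed by $G$.
So each of them has intersection number one with some vanishing cycle.
Choose $\nu$ with $e\cdot\nu=1$.
As the vanishing cycles are conjugate, there is some $a_1\in Ga$ with $a_1\cdot\nu=1$.
Then $a_1+\nu$ lies in $Ga$ as well, and one of $a_1\cdot e$ and $(a_1+\nu)\cdot e$ equals one.
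\end{proof}

\section{Proof of Theorem \ref{thm:main}}

Theorem \ref{thm:main} and Corollary \ref{cor:dP} are both consequences of the next statement, in which $P$ may be a point.

\begin{theorem}\label{thm:family}
Let $\mathcal S\to P$ be a smooth projective family of rational surfaces over a smooth variety.
Suppose that some fibre $S_o$ contains an integral nodal anticanonical curve $B$ which meets every curve in $S_o$.
Let $\mathcal L$ be a line bundle on $\mathcal S$, let $(S,L)$ be a very general fibre, and let $\Delta\in|2L|$ be very general.
Assume that $\Delta$ is smooth and connected, that $K_S\cdot\Delta<0$, and that $T$ is not birational to a K3 surface.
Then conditions (\ref{it:rat})--(\ref{it:geom}) of Theorem \ref{thm:main} are equivalent for every quadric surface bundle $X\to S$ with discriminant $\Delta$.
\end{theorem}

\begin{proof}
The implications (\ref{it:rat})$\Rightarrow$(\ref{it:stab})$\Rightarrow$(\ref{it:dec}) are standard, and (\ref{it:geom})$\Rightarrow$(\ref{it:rat}) is Lemma \ref{lem:rational}.
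We assume that (\ref{it:geom}) fails and show that (\ref{it:dec}) fails.
In particular, the Clifford class $\alpha$ is nonzero, and $K_S+L$ is effective by Lemma \ref{lem:rational}.
We freely replace $P$ by a connected affine \'etale neighbourhood of $o$.

\medskip
\textbf{Step 1.} \emph{We may assume that $(S_o,B,L_o)$ is admissible.}

By adjunction, $\Delta^2=2g(\Delta)-2-2K_S\cdot L\geq0$, so $L$ is nef.
By semicontinuity, $2L_o$ and $K_{S_o}+L_o$ are effective.
Every $(-1)$-curve $E\subset S_o$ deforms to $S$, so $L_o\cdot E\geq0$.
Moreover, $L_o\cdot B=-K_S\cdot L>0$.
There are no other negative curves, so $L_o$ is nef, and
$$
L_o^2=L_o\cdot(K_{S_o}+L_o)+L_o\cdot B>0.
$$
By the Hodge index theorem, the curves of degree zero for $L_o$ are pairwise disjoint $(-1)$-curves.
We deform them and contract them in the whole family.
Then $L_o$ descends to an ample line bundle.
The curve $B$ maps isomorphically onto an anticanonical curve, which again meets every curve.

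The contracted curves of $S$ are disjoint from $\Delta$.
The form $q$ extends over their images by passing to reflexive hulls.
This gives a quadric surface bundle with discriminant $\Delta$ which is birational to $X$ and still violates (\ref{it:geom}).
After the contraction, $N=K_{S_o}+L_o$ is effective.
It is nonzero, since otherwise $T$ would be a K3 surface.
This completes the reduction.

Choose $\delta$ as in Lemma \ref{lem:delta}.
In case (ii) we have $H^1(S_o,F)=0$, so the ruling extends to a morphism $\mathcal S\to\CP^1$.
Then $\Delta\cdot F=2(N-K_{S_o})\cdot F=4$, and $M\cdot F$ is even because (\ref{it:geom}) fails.
After twisting $\mathcal E$, we may assume $M\cdot F=0$, and we fix a rational section of $M$ whose divisor is contained in fibres.
In case (i) we fix any rational section of $M$.

\medskip
\textbf{Step 2.} \emph{Choice of a degeneration.}

By Lemma \ref{lem:system}, we may assume that the spaces $H^0(S_p,2L_p)$, $p\in P$, form a vector bundle $V\to P$.
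Let $U\subset V$ be the open set of sections with smooth zero scheme.
The groups $H^2(T_v)$ with $v\in U$ form a finite \'etale cover of $U$.
All these data, and the ruling in case (ii), are defined over a countable algebraically closed field $k_0\subset\C$.
The point $v\in U$ which defines $(S,\Delta)$ is very general, so we may assume that it lies over the generic point of $U_{k_0}$.

Lift $\alpha$ to $a\in H^2(T)$, and let $U'\to U$ be the connected component of the above cover that contains $(v,a)$.
Since $\alpha\neq0$, we have $a\notin\pi^\ast H^2(S)$, and this property is preserved by parallel transport.

Let $v_0=(o,b^2\delta)\in V$.
We extend the coordinates and the trivialization of Section \ref{sec:monodromy} to nearby fibres of $\mathcal S$.
Then $e$ is defined for all points of a small ball $W\subset V$ around $v_0$, and it is locally constant on $W\cap U$.
By Proposition \ref{prop:monodromy}, there is a point $(v',a')\in U'$ with $v'\in W$ and $a'\cdot e=1$.
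As $W\cap U$ is connected, such a point exists over every $v'\in W\cap U$.

Take an irreducible curve in $V$ through $v_0$ and $v$, and normalize it in a suitable component of its preimage in $U'$.
We obtain a smooth pointed curve $(C,0)\to(V,v_0)$ and a lift $C\setminus\{0\}\to U'$, whose classes $a_t$ satisfy
\begin{equation}\label{eq:pairing}
a_t\cdot e=1\quad\text{for all $t\neq0$ close to $0$.}
\end{equation}
Both $(v,a)$ and the generic point of $C$ lie over the generic point of $U'_{k_0}$.
There is thus a $k_0$-isomorphism $\C\simeq\overline{\C(C)}$ which carries $(v,a)$ to the geometric generic point of $C$.
We use it to regard $X$ as a variety over $\overline{\C(C)}$.
This does not affect (\ref{it:dec}).

From now on we replace $(C,0)$ by finite covers and by open neighbourhoods of $0$ when needed, which preserves (\ref{eq:pairing}).
We may then assume that $(\mathcal E,q,M)$ and the rational section of $M$ are defined over $\C(C)$.
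Let $\mathcal T_C\to\mathcal S_C\to C$ be the induced families.

\medskip
\textbf{Step 3.} \emph{The limit of $X$.}

Write $q=\langle c_1,\dots,c_4\rangle$ over $\C(\mathcal S_C)$, and let $\beta$ be its Clifford invariant.
After a base change of ramification index two at $0$, all $c_i$ have even order along $S_o$.
Multiplying by squares, we may assume that they are units at the generic point of $S_o$.
Let $\bar q=\langle\bar c_1,\dots,\bar c_4\rangle$ be the reduction, a form over $\C(S_o)$.
Its discriminant is the class $\bar d$ of $\delta$, and its Clifford invariant is $\bar\beta=\sum_{i<j}(\bar c_i,\bar c_j)$.

Choose a line bundle $\mathcal A$ on $\mathcal S_C$ and a section $s$ of it with $s|_{S_o}\neq0$, such that all $s^2c_i/c_1$ are regular.
Consider
$$
\mathcal X=\Big\{z_1^2+\sum_{i=2}^4\frac{s^2c_i}{c_1}z_i^2=0\Big\}\subset\CP(\mathcal A\oplus\OO^{\oplus3}).
$$
The first coefficient vanishes nowhere, so $\mathcal X$ is flat over $\mathcal S_C$.
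Hence its fibre $Y$ over $0$ and its geometric generic fibre over $C$ are integral.
The latter is birational to $X$, and the generic fibre of $Y\to S_o$ is the quadric of $\bar q$.
By Theorem \ref{thm:Sch}, it remains to verify conditions (a)--(c) of Proposition \ref{prop:unramified} for $\bar q$.

\medskip
\textbf{Step 4.} \emph{Conditions (a) and (b).}

Let $\Gamma\subset S_o$ be a curve not contained in $\divi(b\delta)$, and let $R$ be the local ring of $\mathcal S_C$ at its generic point.
It is regular of dimension two, and $\mathcal T_C$ induces an \'etale quadratic extension $R'$ of $R$.
The class $\pi^\ast\beta$ is unramified on the generic fibre of $\mathcal T_C\to C$, where it is the Clifford class.
It is unramified along the special fibre, because the $c_i$ are units there.
By purity, it lies in $\Br(R')$.
Restricting to the special fibre, we find that $\bar\beta$ becomes unramified over $\Gamma$ after adjoining $\sqrt{\bar d}$.
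This is (a).

In case (ii), suppose that $\Gamma$ dominates $\CP^1$.
A curve in the generic fibre of $\mathcal S_C$ whose closure contains $\Gamma$ is neither $\Delta$ nor contained in a fibre of the ruling.
By our choice of the section of $M$, the form $q$ is non-degenerate along such a curve.
So $\beta$ itself lies in $\Br(R)$, which gives (b).

\medskip
\textbf{Step 5.} \emph{Condition (c).}

The classes $a$ and $\sum_{i<j}(c_i)\cup(c_j)$ agree over the function field of the geometric generic fibre of $\mathcal T_C$, since both represent $\alpha$.
After a finite base change, there is therefore a divisor $Z\subset\mathcal S_C$, not containing $S_o$, such that the $c_i$ are units outside $Z$ and such that these two classes agree in $H^2(T_t\setminus\pi^{-1}Z)$ for all $t\neq0$ close to $0$.

Choose $0<\epsilon_2\ll\epsilon_1\ll1$.
Then $\gamma$ is disjoint from $Z\cap S_o$, and hence from $Z\cap S_t$ for $t$ close to $0$.
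Let $n_i$ be the order of $\bar c_i$ along the branch $y=0$ of $B$, and let $m_i$ be the order of $(y^{-n_i}\bar c_i)|_{y=0}$ at $x=0$.
On $\gamma$, the function $\bar c_i$ has the same winding numbers as $x^{m_i}y^{n_i}$, and so does $c_i|_{S_t}$ for $t$ close to $0$.
Thus (\ref{eq:pairing}) gives
$$
1=a_t\cdot e\equiv\sum_{i<j}(m_in_j-m_jn_i)\pmod2.
$$
The residue of $(\bar c_i,\bar c_j)$ along $B$ is the class of $\bar c_i^{\,n_j}/\bar c_j^{\,n_i}$.
The right hand side is therefore, modulo $2$, the order of $\del_B\bar\beta$ at the point $x=0$ of this branch.
This is (c), and the theorem is proved.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For $\CP^1\times\CP^1$, we take $P$ to be a point and $B$ an irreducible nodal curve of bidegree $(2,2)$.
Otherwise, let $P$ be the space of $n$ distinct ordered points of $\CP^2$ and let $\mathcal S$ be the universal blow-up.
Identify the smooth locus of a nodal cubic with $\C^\ast$, with a flex as origin, and let $o$ consist of $n$ multiplicatively independent points on it.
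The strict transform $B$ of the cubic is anticanonical, and $\Pic(S_o)\to\Pic(B)$ is injective.
Hence no curve is disjoint from $B$.
Every line bundle on $S$ extends to $\mathcal S$ and there are only countably many of them, so Theorem \ref{thm:family} applies.
\end{proof}

\section{Applications}

\subsection{Quadric surface bundles over del Pezzo surfaces}

\begin{proof}[Proof of Corollary \ref{cor:dP}]
Each of these surfaces has an integral nodal anticanonical curve.
In degree at least three, take a general tangent hyperplane section.
In degree two, take the preimage of a general tangent line of the branch quartic.
For a general surface of degree one, take a singular member of the anticanonical pencil.
The curve is ample, so Theorem \ref{thm:family} applies with $P$ a point.

If $K_S+L$ is big, then $T$ is of general type.
Moreover, $(K_S+L)\cdot F>0$ for every ruling, so $\Delta\cdot F>4$.
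This gives the last assertion.
\end{proof}

For example, let $\Delta\subset\CP^1\times\CP^1$ be very general of bidegree $(2m,2n)$ with $1\leq m\leq n$, and let $X$ be any quadric surface bundle with discriminant $\Delta$.
\begin{enumerate}[(I)]
\item If $m=1$, then $X$ has a rational section and is rational.
\item If $m=2$ and $n\geq3$, let $F$ be a fibre with $\Delta\cdot F=4$.
Then $X$ is rational if $M\cdot F$ is odd or if there is a rational section, and $X$ is not stably rational otherwise.
\item If $m\geq3$, then $X$ is stably rational if and only if it has a rational section.
\end{enumerate}

\subsection{The remaining cases}\label{subsec:K3}
Suppose that all assumptions of Theorem \ref{thm:main} hold, except that $T$ is birational to a K3 surface.
After the contraction in Step 1 we must have $N=0$, since otherwise $p_g(T)\geq1+\frac12N\cdot L\geq2$.
So $S$ becomes a del Pezzo surface and $\Delta\in|-2K_S|$.

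By Lemma \ref{lem:rational}, $X$ is rational unless $M$ has even degree on the fibres of all rulings.
On $\CP^1\times\CP^1$, this forces $M\equiv0$ modulo $2$.
On a blow-up of $\CP^2$, the rulings by lines through the blown-up points force $M\equiv0$ or $M\equiv K_S$ modulo $2$.
Only these two parities remain.
Over $\CP^2$, they are the parities of the two open types $(0,2,2,2)$ and $(1,1,1,3)$ of \cite{Sch}.

Our degeneration gives no information in these cases.
The section $\delta$ is constant, so the limiting quadric has trivial discriminant.
The class $\beta_0$ of Proposition \ref{prop:unramified} is then its Clifford invariant, which vanishes over its function field.

\end{document}
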